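\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath} \usepackage{amssymb} \usepackage{amsthm}
\usepackage{enumerate}

\def\a{{\mathfrak{a}}}
\def\b{{\mathfrak{b}}}
\def\cc{{\mathfrak{c}}}
\def\dd{{\mathfrak{d}}}
\def\m{{\mathfrak{m}}}
\def\n{{\mathfrak{n}}}
\def\p{{\mathfrak{p}}}
\def\q{{\mathfrak{q}}}
\def\Q{{\mathbb{Q}}}
\def\Z{{\mathbb{Z}}}
\def\PP{{\mathbb{P}}}
\def\J{{\mathcal{J}}}
\def\OO{{\mathcal{O}}}
\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\def\Tor{\operatorname{Tor}}
\def\Tr{\operatorname{Tr}}
\def\Div{\operatorname{div}}
\def\pr{\operatorname{pr}}
\def\perfd{{\mathrm{perfd}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem*{cl}{Claim}

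\title[Localization of test ideals in mixed characteristic]{Localization of big Cohen-Macaulay\\ test ideals in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Ma and Schwede \cite{MS2} defined big Cohen-Macaulay (BCM) test ideals to play the part of multiplier ideals in mixed characteristic.
We settle the localization problem for these ideals.
First, the BCM test ideals of an arbitrary complete normal local domain commute with localization at primes containing $p$, and more generally with regular base change.
Second, they become multiplier ideals when $p$ is inverted.
It follows that, on a normal scheme of finite type over an excellent local ring with a dualizing complex, they are the completed stalks of one coherent sheaf, which is computed by a single alteration.
Such statements were known for schemes of finite type over a discrete valuation ring.
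In an appendix we show that splinter loci of $\Q$-Gorenstein schemes of finite type over a complete discrete valuation ring are open.
\end{abstract}

\maketitle

\section*{Introduction}
Using perfectoid big Cohen-Macaulay algebras, Ma and Schwede \cite{MS2} attached an ideal $\tau(R,\Delta)$, the BCM test ideal, to a complete normal local domain $R$ of mixed characteristic $(0,p)$ and an effective $\Q$-divisor $\Delta$ such that $K_R+\Delta$ is $\Q$-Cartier.
It has many of the properties of a multiplier ideal.
For example, it satisfies a restriction theorem and a transformation rule under finite maps.
Its definition, however, refers to the maximal ideal, and gives no evident relation between the ideals attached to different points of a scheme.
The purpose of this paper is to establish that relation.

Multiplier ideals commute with localization by construction, and in positive characteristic the same is true of the big test ideals of F-finite rings by the work of Lyubeznik and Smith \cite{LS} and of Hara and Takagi \cite{HT}.
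In mixed characteristic the question was raised in \cite[Question 9.3]{MS1} for an earlier variant of $\tau(R,\Delta)$, and it reappears in \cite[Conjecture 8.1]{HLS} for the variant defined by $R^+$.
Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{BMP2} solved it for the BCM test ideals of schemes of finite type over a discrete valuation ring.
Their proof uses the $p$-adic Riemann-Hilbert functor on the generic fiber, and so does not cover a general complete local ring, or even a divisor defined by a power series in $\Z_p[[x_2,\dots,x_d]]$.
Localization and base change results for perfectoid pure thresholds have since been obtained in \cite{CFM}.
Our first result has no hypothesis of finite type and no hypothesis on residue fields: if $R\to R'$ is a regular homomorphism of complete normal local domains of mixed characteristic, for instance $R\to\widehat{R_\p}$ with $p\in\p$, then $\tau(R,\Delta)R'=\tau(R',\Delta_{R'})$ (Corollary \ref{basechange}).

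At primes not containing $p$ one expects to find the multiplier ideal.
Ma and Schwede \cite{MS2} proved that $\tau(R,\Delta)[1/p]\subseteq\J(R[1/p],\Delta)$, and equality was proved in \cite{BMP2} for pairs of finite type over a discrete valuation ring.
Our second result, whose proof uses that case, is that equality holds for every complete normal local domain (Theorem \ref{multiplier}).
Combining the two results, we show that on a normal scheme of finite type over any excellent local ring with a dualizing complex the BCM test ideals glue to a coherent sheaf, and that this sheaf is the image of the slightly perturbed trace map of a single alteration (Theorem \ref{single} and Corollary \ref{sheaf}).
This is the mixed characteristic form of a theorem of Blickle, Schwede and Tucker \cite{BST}.

Our approach resembles the treatment of rings with finite F-representation type by Takagi and Takahashi \cite[Definition 2.1 and Theorem 2.9]{TT}.
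They control the infinitely many modules $\Hom_R({}^e\!R,M)\cdot x$ by expanding $x$ along a decomposition of ${}^e\!R$ into copies of finitely many modules. A degree bound on the coordinates, of a kind going back to \cite{ABL}, then confines a descending chain to a space of finite dimension.
A BCM test ideal has the same shape, with a big Cohen-Macaulay algebra $B$ in place of ${}^e\!R$.
No such decomposition of $B$ is available.
We show, however, that modulo $p^m$, and after multiplication by an arbitrarily small power of a fixed element, $x$ has a finite expansion whose coordinates come from one finitely generated module, independent of $B$ and of the point under consideration (Theorem \ref{main}).
The expansion is produced by the mechanism of the almost purity theorems of Andr\'e \cite{AnY} and of Bhatt and Scholze \cite{BS}, which were applied to BCM test ideals at the closed point in \cite{CLM}.

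In the appendix we use the degree bound itself.
It is asked in \cite[Section 1.2]{BMP2} whether the trace images of alterations stabilize with no perturbation at all.
We prove this over a complete discrete valuation ring (Theorem \ref{unperturbed}), and deduce that splinter loci of $\Q$-Gorenstein schemes are open in that setting (Corollary \ref{splinter}).
Openness was known in positive characteristic \cite{DT}, and for $p$-almost splinters \cite{BMP2}.

\section{Test modules of complete local rings}
We fix a prime number $p$.
Local rings are Noetherian, and mixed characteristic means $(0,p)$.
The absolute integral closure of a domain $R$ is denoted by $R^+$.
All exponents are nonnegative rational numbers. For $f\in R^+$, the element $f^t\in R^+$ is determined up to a root of unity, the choice of which will never matter.
If $N\subseteq R^r$ is a submodule and $B$ is an $R$-algebra, then $NB$ is the submodule of $B^r$ generated by $N$.

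\begin{defn}
Let $(R,\m)$ be a complete local domain of mixed characteristic.
A \textit{BCM algebra} over $R$ is an $\m$-adically complete perfectoid $R^+$-algebra $B\ne0$ on which one, and hence every, system of parameters of $R$ is a regular sequence.
\end{defn}

This notion is unchanged if $R$ is replaced by a finite extension in $R^+$.
Completeness is harmless, since the $\m$-adic completion of a perfectoid ring is perfectoid \cite[Proposition 2.1.11]{CS}.
We collect the known facts that we need.

\begin{thm}\label{known}
Let $(R,\m)$ be a complete local domain of mixed characteristic.
\begin{enumerate}[\rm (1)]
\item \textup{(\cite{Bh})} The $\m$-adic completion $\widehat{R^+}$ is a BCM algebra.
\item \textup{(\cite[Theorem G]{MS2})} The members of any set of BCM algebras map, as $R^+$-algebras, to a common BCM algebra.
\item \textup{(\cite{Ga})} For every BCM algebra $B$ and every $0\ne c\in R$ there is a map $B\to\widetilde B$ of BCM algebras such that, whenever $N\subseteq R^r$ and $v\in B^r$ satisfy $c^\delta v\in NB$ for all $\delta>0$, one has $v\in N\widetilde B$.
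\item \textup{(\cite[Corollary 5.1]{RS})} If an ideal $\a\subseteq R^+$ has $\ell$ generators and $k\ge1$, then every element of $R^+$ integral over $\a^{\ell+k-1}$ lies in $\a^kB$ for every BCM algebra $B$.
\end{enumerate}
\end{thm}

In (3), one obtains $\widetilde B$ from $\prod_{e\ge0}B$ by inverting $(c^{1/p^e})_e$ and completing.
In (4), the cited result is applied to a finite extension of $R$ containing the elements involved.

\begin{defn}[\textup{cf. \cite[Definition 2.1]{TT}}]\label{Idef}
Let $(A,\m)$ be a complete regular local ring of mixed characteristic and let $v=(v_1,\dots,v_r)\in(A^+)^r$.
For a BCM algebra $B$ over $A$, set
$$I(v,B):=\Hom_A(B,A)\cdot v=\{(\phi(v_1),\dots,\phi(v_r))\mid\phi\in\Hom_A(B,A)\}\subseteq A^r.$$
We denote by $I_A(v)$ the intersection of the $I(v,B)$ over all $B$.
\end{defn}

\begin{lem}\label{Ibasic}
In the situation of Definition \ref{Idef}, let $0\ne c\in A$ and let $N\subseteq A^r$ be a submodule.
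\begin{enumerate}[\rm (1)]
\item If $v\in NB$, then $I(v,B)\subseteq N$. The converse holds if $N$ has finite colength.
\item $I_A(v)=I(v,B)$ for all sufficiently large $B$, and $I_A(\sigma v)=I_A(v)$ for every $A$-automorphism $\sigma$ of $A^+$.
\item If $c^\delta v\in NB$ for some $B$ and all $\delta>0$, then $I_A(v)\subseteq N$.
\item \textup{(cf. \cite[Theorem C]{MS2})} $I_A(c^\epsilon v)=I_A(v)$ for all sufficiently small $\epsilon>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The first assertion is clear.
Since $B$ is flat over $A$ and complete, it is the completion of a free module.
Write $v=\sum_jw_jb_j$ in a topological basis $\{b_j\}$, with $w_j\in A^r$ tending to zero.
Every $w_j$ lies in $I(v,B)$, so that $v\in I(v,B)B+\m^kB^r$ for all $k$.

(2) A map $B\to B'$ gives $I(v,B')\subseteq I(v,B)$, so Theorem \ref{known} (2) applies. Twisting by $\sigma$ permutes the BCM algebras.

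(3) This follows from (1) and Theorem \ref{known} (3).

(4) The modules $I_A(c^\epsilon v)\subseteq I_A(v)$ increase as $\epsilon$ decreases; let $N$ be their stable value.
For large $B$ we have $c^\epsilon v\in(N+\m^kA^r)B$ for all $\epsilon$ and $k$, by (1) and (2). Hence $I_A(v)\subseteq N$ by (3).
\end{proof}

\begin{defn}[\textup{\cite{MS2}, \cite{BMP1}}]
Let $R$ be a complete normal local domain of mixed characteristic with canonical module $\omega_R$, and let $0\ne f\in R$.
We set
$$\tau(\omega_R,f^t):=\bigcap_B\Hom_R(B,\omega_R)\cdot f^t\ \subseteq\ \tau_+(\omega_R,f^t):=\Hom_R(\widehat{R^+},\omega_R)\cdot f^t,$$
where $B$ runs through the BCM algebras, and call $\tau(\omega_R,f^t)$ the \textit{BCM test module}.
We omit $f^t$ when $t=0$.
\end{defn}

\begin{rem}\label{taurem}
(1) By local duality, $\Hom_R(B,\omega_R)\cdot f^t$ is the annihilator in $\omega_R$ of the kernel of $f^t:H^d_\m(R)\to H^d_\m(B)$, where $d=\dim R$. This is the usual definition.
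If $\Delta\ge0$, $K_R\ge0$ and $n(K_R+\Delta)=\Div f$, then the BCM test ideal $\tau(R,\Delta)$ is $\tau(\omega_R,f^{1/n})\subseteq R\subseteq R(K_R)$.
The pair is \textit{BCM-regular} if this ideal is $R$.
It is therefore enough to study test modules.

(2) Let $R$ be finite over a complete regular local subring $A$, with module generators $s=(s_1,\dots,s_r)$.
Evaluation at $s$ embeds $\omega_R=\Hom_A(R,A)$ in $A^r$. Since $\Hom_R(B,\omega_R)=\Hom_A(B,A)$, we have
$$\tau(\omega_R,f^t)=I_A(f^ts),\qquad\tau_+(\omega_R,f^t)=I(f^ts,\widehat{A^+}).$$

(3) Let $R_1$ be the normalization of $R[f^t]$ and $\Tr:\omega_{R_1}\to\omega_R$ the trace map.
The same adjunction shows that $\tau(\omega_R,f^tc^\epsilon)=\Tr(f^t\tau(\omega_{R_1},c^\epsilon))$ for $0\ne c\in R$, and likewise for $\tau_+$.
\end{rem}

Now let $R$ be an excellent normal domain with a dualizing complex.
Our alterations $Y\to\Spec R$ are normal and integral, with function field in a fixed algebraic closure, and they form a directed system.
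When $f^t$ is a function on $Y$, we put
$$\tau_Y(f^t):=\Tr\bigl(f^tH^0(Y,\omega_Y)\bigr)\subseteq\omega_R.$$
These modules decrease as $Y$ grows.
If $R$ is complete local of mixed characteristic, then by \cite[Lemma 4.8 and Corollary 4.13]{BMP1},
\begin{equation}\label{plusalt}
\tau_+(\omega_R,f^t)=\bigcap_Y\tau_Y(f^t).
\end{equation}

If $R$ contains $\Q$, then $(\Spec R,\Div f)$ has a log resolution $W$ by \cite{Te}, and the \textit{multiplier module} is $\J(\omega_R,f^t):=H^0(W,\omega_W(-\lfloor t\Div_Wf\rfloor))$.
It commutes with regular base change.
It equals $\tau_Y(f^t)$ for every regular $Y$, by the standard computation on a cyclic cover of $W$ (see \cite[Section 8]{BST}).
For a complete normal local domain containing $\Q$, we define $\tau(\omega_R,f^t)$ to be $\J(\omega_R,f^t)$.

\section{Localization at primes containing $p$}
In this section we prove that $I_A(v)$ commutes with regular base change.
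Let $\Lambda$ be a Cohen ring of an arbitrary field $k$ of characteristic $p$, and put $A=\Lambda[[x_2,\dots,x_d]]$ and $\overline A=A/pA$.
For $q=p^e$, let $\Lambda_e$ be the Cohen ring of $k^{1/q}$ obtained by adjoining $q^{\rm th}$ roots of fixed lifts of a $p$-basis of $k$ and completing. Set
$$A_e=\Lambda_e[p^{1/q}][[x_2^{1/q},\dots,x_d^{1/q}]].$$
This is a complete regular local ring, flat over $A$, and $A_e/p^{1/q}A_e=\overline A^{1/q}$.
Let $P$ be the $p$-adic completion of $\bigcup_eA_e$.
It is $p$-torsion free and Frobenius induces an isomorphism $P/p^{1/p}P\to P/pP$, so $P$ is perfectoid.

We use the following properties of perfectoid rings.
They are reduced, and are closed under $p$-completed tensor products \cite[Section 2.1]{CS}.
A finitely presented finite algebra $D$ over a perfectoid ring $E$ has a universal map to a perfectoid ring $D_\perfd$, and $E\to D_\perfd$ is surjective if $E\to D$ is \cite[Theorems 7.4 and 10.11, Corollary 8.14]{BS}.
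Finally, the structure presheaf on perfectoid rings is a sheaf for the $p$-complete arc topology \cite[Proposition 8.10]{BS}.

\begin{lem}\label{extend}
For every $p$-torsion free perfectoid $A$-algebra $B$, there are a $p$-torsion free perfectoid $B$-algebra $C$, faithfully flat over $B$ modulo every power of $p$, and an $A$-algebra map $P\to C$.
\end{lem}
\begin{proof}
The rings $\overline A$ and $\overline A^{1/q}$ are regular, so their cotangent complexes over $\mathbb F_p$ are flat modules in degree zero.
Hence the cotangent complex of $A_e/pA_e=\overline A^{1/q}[\pi]/(\pi^q)$ over $\overline A$ has Tor-amplitude in $[-1,0]$, and so has that of $P/pP$.
Thus $B\to B\widehat\otimes_AP$ is a quasisyntomic cover.
By \cite[Proposition 7.11]{BS}, a quasisyntomic cover of a perfectoid ring $B$ maps to a perfectoid ring which is $p$-completely faithfully flat over $B$.
\end{proof}

From now on, $A\to A'$ denotes a regular homomorphism, not necessarily local, to a complete local ring of residue characteristic $p$.
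Then $A'$ and $\overline{A'}=A'/pA'$ are regular.
We fix an extension $A^+\to A'^+$.

\begin{lem}\label{pure}
Let $B$ be a BCM algebra over $A'$ and take $C$ as in Lemma \ref{extend}.
Then $L\otimes_AA_e\to L\otimes_{A'}C$ is injective for every $A'$-module $L$ of finite length and every $e$.
\end{lem}
\begin{proof}
Let $p,z$ be a regular system of parameters of $A'$, where $z=z_2,\dots,z_h$.
It is a regular sequence on $C$, so $\Tor_1^{A'}(A'/(p,z),C)=0$.
By induction on the length we may therefore assume that $L=A'/(p,z)$.
Put $D=A'\otimes_AA_e$ and $\pi=p^{1/q}$. We must show that $D/(p,z)\to C/(p,z)$ is injective.

The relative Frobenius map of a regular homomorphism is flat by the theorem of Radu and Andr\'e \cite{An2}. Hence
$$D/\pi D=\overline{A'}\otimes_{\overline A}\overline A^{1/q}\longrightarrow\overline{A'}^{1/q}$$
is faithfully flat, and $D/\pi D$ is a regular local ring with system of parameters $z$.
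Since $\pi^q,z$ is a regular sequence on $C$ with nonzero quotient, so is $\pi,z$.
The $z$-adic completion of $C/\pi C$ is then a balanced big Cohen-Macaulay algebra over $D/\pi D$, and so is faithfully flat over it.
In particular $D/(\pi,z)\to C/(\pi,z)$ is injective.

A nonzero element of $D/(p,z)$ has the form $\pi^ja$ with $j<q$ and $a\notin(\pi,z)D$.
The $j^{\rm th}$ graded piece of the $\pi$-adic filtration of $C/(p,z)$ is $C/(\pi,z)$, and the class of $\pi^ja$ there is the image of $a$, which is not zero.
\end{proof}

Let $R\subseteq A^+$ be a finite extension of $A$.
Let $\Sigma$ be the finite set of $A$-embeddings $R\to A^+$, and $\iota\in\Sigma$ the inclusion.
Recall that the Noether different $\dd(R/A)$ is the image under the multiplication map $\mu:R\otimes_AR\to R$ of the annihilator of $\ker\mu$.
It defines the ramification locus of $R$ over $A$, so it is not zero.
If $\theta=\sum y_i\otimes y_i'$ annihilates $\ker\mu$, then $\sum\sigma(y_i)y_i'$ is killed by $\sigma(y)-y$ for all $y\in R$, and hence vanishes for $\sigma\ne\iota$.

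\begin{thm}\label{main}
With the above notation, let $v\in R^r$.
\begin{enumerate}[\rm (1)]
\item $I_A(v)A'=\sum_{\sigma\in\Sigma}I_{A'}(\sigma v)$.
\item For every $p$-torsion free perfectoid $A^+$-algebra $B$ and all $c\in\dd(R/A)$, $\sigma\in\Sigma$, $\delta>0$ and $m\ge1$, one has
$$\sigma(c)^\delta\,\sigma(v)\in(I_A(v)+p^mA^r)B.$$
\end{enumerate}
\end{thm}
\begin{proof}
Let $S\subseteq A^+$ be the normalization of $A$ in a finite Galois extension containing $R$, with group $G$.
Put $Q=(S\otimes_AP)_\perfd$ and $Q_R=(R\otimes_AP)_\perfd$.
The map $P\to Q$ is an arc cover, because $A\to S$ is a finite extension.
So is $Q\widehat\otimes_PQ\to\prod_GQ$, because two $A$-algebra maps from $S$ to a domain differ by an element of $G$.
Hence the latter map is injective and $P$ is the equalizer of the two maps $Q\to Q\widehat\otimes_PQ$. In other words, $P=Q^G$.
Each $\sigma\in\Sigma$ induces a map $\sigma:Q_R\to Q$, and we obtain a trace map
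$$\Tr=\sum_{\sigma\in\Sigma}\sigma:Q_R\longrightarrow P.$$

Fix $m\ge1$.
For each $b\in Q_R$, choose $e$ and $w_b\in A_e^r$ congruent to $\Tr(bv)$ modulo $p^mP^r$, and define
$$N_m:=p^mA^r+\sum_{b\in Q_R}\Hom_A(A_e,A)\cdot w_b\subseteq A^r.$$
The $A$-module $A_e$ is the completion of a free module, and submodules of $A_e^r$ are closed.
As in Lemma \ref{Ibasic} (1), it follows that $w_b\in N_mA_e$. Thus $\Tr(bv)\in N_mP$ for all $b$.

\begin{cl}
For $B$, $c$, $\sigma$ and $\delta$ as in (2), one has $\sigma(c)^\delta\sigma(v)\in N_mB$.
\end{cl}
\begin{proof}[Proof of Claim]
Twisting $B$ by an automorphism of $A^+$, we may assume that $\sigma=\iota$.
Take $C$ as in Lemma \ref{extend}. The maps from $S$ and $P$ induce a map $Q\to C$.
Consider the perfectoid ring $E=Q_R\widehat\otimes_PC$ and the surjections
$$\pr_\sigma:E\to C,\qquad b\otimes a\mapsto\sigma(b)a\qquad(\sigma\in\Sigma).$$
Since $c\in\dd(R/A)$, there is $\theta\in E$, coming from $R\otimes_AR$, with $\pr_\iota(\theta)=c$ and $\pr_\sigma(\theta)=0$ for $\sigma\ne\iota$.
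Write $(E/\theta E)_\perfd=E/J$.
By the universal property, $\pr_\sigma(J)=0$ for $\sigma\ne\iota$.
The completed base change of $E/J$ along $\pr_\iota$ is perfectoid, hence reduced, and $c$ vanishes in it. So $c^\delta$ vanishes in it too, and therefore $c^\delta\in\pr_\iota(J)+p^mC$.

Approximating a suitable element of $J$ modulo $p^m$ by a finite sum $\sum_ib_i\otimes a_i$, we find that $\sum_i\sigma(b_i)a_i$ is congruent modulo $p^mC$ to $c^\delta$ if $\sigma=\iota$ and to $0$ otherwise.
This gives the finite expansion
$$c^\delta v\equiv\sum_{\sigma\in\Sigma}\sum_ia_i\sigma(b_i)\sigma(v)=\sum_ia_i\Tr(b_iv)\pmod{p^mC^r}.$$
Hence $c^\delta v\in N_mC$. Since $B/p^mB\to C/p^mC$ is faithfully flat, $c^\delta v\in N_mB$.
\end{proof}

Put $I'=\sum_\sigma I_{A'}(\sigma v)$. We now show that
\begin{equation}\label{Nm}
I'+p^mA'^r=N_mA'.
\end{equation}
Choose $0\ne c\in\dd(R/A)\cap A$.
The claim, applied to a BCM algebra over $A'$, and Lemma \ref{Ibasic} (3) give $I'\subseteq N_mA'$.

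For the other inclusion, let $N'\subseteq A'^r$ be any submodule of finite colength containing $I'+p^mA'^r$, and put $L=A'^r/N'$.
By Lemma \ref{Ibasic} there is a BCM algebra $B$ over $A'$ with $\sigma(v)\in N'B$ for all $\sigma$.
Take $C$ as in Lemma \ref{extend}.
For $b\in Q_R$, the image of $\Tr(bv)=\sum_\sigma\sigma(b)\sigma(v)$ lies in $N'C$, and hence so does that of $w_b$.
By Lemma \ref{pure}, $w_b$ maps to zero in $L\otimes_AA_e$.
Applying $1\otimes\phi$ with $\phi\in\Hom_A(A_e,A)$, we get $\phi(w_b)\in N'$.
Thus $N_mA'\subseteq N'$, and intersecting over all $N'$ proves \eqref{Nm}.

The module $N_m$ does not depend on $A'$.
Taking $A'=A$ in \eqref{Nm} and using Lemma \ref{Ibasic} (2), we obtain $N_m=I_A(v)+p^mA^r$, so the claim is assertion (2).
Moreover, \eqref{Nm} now reads $I'+p^mA'^r=I_A(v)A'+p^mA'^r$ for all $m$, and (1) follows from Krull's intersection theorem.
\end{proof}

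We recall that a flat local homomorphism of complete local rings with geometrically regular closed fiber is regular \cite{An1}.
In particular, a regular local homomorphism induces a regular homomorphism of completions.

\begin{cor}\label{basechange}
Let $R\to R'$ be a regular homomorphism of complete normal local domains of mixed characteristic, and identify $\omega_{R'}$ with $\omega_R\otimes_RR'$. Then for every $0\ne f\in R$ and every $t$,
$$\tau(\omega_R,f^t)R'=\tau(\omega_{R'},f^t).$$
\end{cor}
\begin{proof}
Choose a finite extension $A=\Lambda[[x_2,\dots,x_d]]\subseteq R$ inducing an isomorphism of residue fields, and let $A\to A'$ be as above.
The ring $R\otimes_AA'$ is normal, so it is a product of complete normal local domains $R_j$, each a finite extension of $A'$.
Apply Theorem \ref{main} (1) to the ring $R[f^t]$ and the vector $v=f^ts$ of Remark \ref{taurem} (2).
Each $\sigma\in\Sigma$ induces an embedding of one of the $R_j$ in $A'^+$, every $R_j$ occurs in this way, and $I_{A'}(\sigma v)=\tau(\omega_{R_j},f^t)$. Therefore
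$$\tau(\omega_R,f^t)\otimes_AA'=\bigoplus_j\tau(\omega_{R_j},f^t).$$
This proves the assertion whenever $R'$ is one of the $R_j$.

In general, $R\to R'$ factors as $R\to\widehat{R_\p}\to R'$ with the second map local.
The ring $\widehat{R_\p}$ is a factor of $R\otimes_A\widehat{A_{\p\cap A}}$, so we may assume that $R\to R'$ is local.
By \cite[$0_{\rm IV}$, 19.7.1 and 19.7.2]{EGA}, its closed fiber lifts to a complete local flat $A$-algebra $A'$, and such a lift to $R$ is unique up to isomorphism.
Then $A\to A'$ is regular and $R'\cong R\otimes_AA'$.
\end{proof}

The second part of the theorem supplies test elements. Results of this kind also appear in \cite{BMP2}.

\begin{cor}\label{testelt}
Let $R$ be a complete normal local domain of mixed characteristic, and let $c$ be a nonzero multiple of $pf$ such that $R[1/c]$ is regular.
Then $\tau_+(\omega_R,f^tc^\epsilon)\subseteq\tau(\omega_R,f^t)$ for every $\epsilon>0$.
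\end{cor}
\begin{proof}
The normalization of $R[f^t]$ is \'etale over $R[1/c]$, so by Remark \ref{taurem} (3) we may assume that $t=0$.
Let $\cc$ be the sum of the ideals $\dd(R/A)$ over all finite extensions $A=\Lambda[[x_2,\dots,x_d]]\subseteq R$.

We first check that $c\in\sqrt\cc$.
Otherwise, since $R[1/p]$ is Jacobson, there is a prime $\q\supseteq\cc$ with $c\notin\q$ and $\dim R/\q=1$.
The ring $R_\q$ is regular.
By prime avoidance, it has a regular system of parameters $x_2,\dots,x_d\in\q$ such that $p,x_2,\dots,x_d$ is a system of parameters of $R$.
As the residue field of $\q$ has characteristic zero, $R$ is unramified over $\Lambda[[x_2,\dots,x_d]]$ at $\q$. This contradicts $\cc\subseteq\q$.

Thus $c^k\in(g_1,\dots,g_\ell)$ for some $k\ge1$, with each $g_i$ in some $\dd(R/A)$.
By Theorem \ref{main} (2) and Remark \ref{taurem} (2), $\tau_+(\omega_R,g_i^\delta)\subseteq\tau(\omega_R)$ for all $\delta>0$.
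Take $\delta=\epsilon/k\ell$.
Then $c^\epsilon$ is integral over $(g_1^\delta,\dots,g_\ell^\delta)^\ell$, so it lies in $(g_1^\delta,\dots,g_\ell^\delta)\widehat{R^+}$ by Theorem \ref{known} (4).
Hence $\tau_+(\omega_R,c^\epsilon)\subseteq\sum_i\tau_+(\omega_R,g_i^\delta)\subseteq\tau(\omega_R)$.
\end{proof}

\section{Comparison with multiplier modules}
In this section we treat the primes that do not contain $p$.
We start from the case of finite type.

\begin{thm}[\textup{\cite[Theorem B]{BMP2}}]\label{finitetype}
Let $X$ be a normal integral scheme, flat and of finite type over a complete discrete valuation ring $V$ of mixed characteristic, and let $\Gamma\ge0$ be a $\Q$-Cartier divisor.
There is a coherent subsheaf $\tau(\omega_X,\Gamma)\subseteq\omega_X$ which restricts to the multiplier module on $X[1/p]$ and whose completed stalks on the special fiber are the BCM test modules.

If $X$ is projective, $L$ is ample and $j\gg0$, then $H^0(X,\tau(\omega_X)\otimes L^j)$ lies in the image of $H^0(Y,\omega_Y\otimes L^j)$ for every alteration $Y\to X$.
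\end{thm}

We first pass from polynomials to power series. Truncation is used to the same end in characteristic zero in \cite{dFM}.

\begin{lem}\label{regular}
Let $A=\Lambda[[x_1,\dots,x_n]]$ with $n\ge1$, let $0\ne h\in A$ and let $t>0$.
Then $\J(\omega_{A[1/p]},h^t)\subseteq\tau(\omega_A,h^t)[1/p]$.
\end{lem}
\begin{proof}
We identify $\omega_A$ with $A$ and drop it from the notation.
Let $\n\subseteq A$ be the contraction of a maximal ideal of $A[1/p]$.
It suffices to prove that $\J(h^t)\subseteq(\tau(h^t)+\n^N)[1/p]$ for every such $\n$ and every $N$.
All the rings $A/\n^K$ are finite over $\Lambda$, so they are quotients of $A_0=\Lambda[x_1,\dots,x_n]$, and $\n$ is generated by $\n_0=\n\cap A_0$.

Choose an integer $q>0$ such that $a=tq$ is an integer and $\J(h^{t+2/q})=\J(h^t)$.
Let $\ell\ge n$ bound the number of generators of $\n$, and put $K=q(N+\ell)$.
Write $h=h_0+z$ with $0\ne h_0\in A_0$ and $z\in\n^K$.
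On $A_0[1/p]$, Musta\c t\u a's formula \cite{Mu} states that $\J((\a+\b)^u)\subseteq\sum_{\lambda+\mu=u}\J(\a^\lambda)\J(\b^\mu)$. It gives
$$\J\bigl((h_0A_0+\n_0^K)^{t+2/q}\bigr)\subseteq\J(h_0^{t+1/q})+\J(\n_0^{N+\ell})\subseteq\J(h_0^{t+1/q})+\n_0^N[1/p].$$
Extending along the regular map $A_0\to A$ and applying Theorem \ref{finitetype} to $h_0$, we obtain
$$\J(h^t)=\J(h^{t+2/q})\subseteq\bigl(\tau(h_0^{t+1/q})+\n^N\bigr)[1/p].$$

In $A^+$, the element $h_0^{1/q}$ is integral over $(h^{1/q},z^{1/q})$, and $z^{1/q}$ is integral over $\n^{N+\ell}A^+$.
By Theorem \ref{known} (4), for every BCM algebra $B$,
$$h_0^{(a+1)/q}\in(h^{1/q},z^{1/q})^aB\subseteq h^tB+\n^NB.$$
Taking $B$ large and applying $\Hom_A(B,A)$, we conclude that $\tau(h_0^{t+1/q})\subseteq\tau(h^t)+\n^N$.
\end{proof}

Next, let $R$ be a complete normal local domain of mixed characteristic, finite over its subring $A=\Lambda[[x_2,\dots,x_d]]$.
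Choose $y$ in the maximal ideal of $R$ generating the extension of fraction fields.
Let $F\in A[T]$ be its minimal polynomial and $g\in A$ the discriminant of $F$.
Put $A'=A[[T]]$ and $R_0=A[y]=A'/FA'$.
We identify $\omega_{A'}$ with $A'$, and by adjunction we regard $\omega_R\subseteq\omega_{R_0}$ as an ideal of $R_0$.

\begin{lem}\label{adjunction}
For $0<\epsilon<1$, the image of $\tau(\omega_{A'},F^{1-\epsilon}g^{2\epsilon})$ in $R_0$ is contained in $\tau(\omega_R)$.
\end{lem}
\begin{proof}
By local duality over $R_0$, the ideal $\tau(\omega_R)$ is the annihilator of the kernel of $H^d_\m(R_0)\to H^d_\m(B)$ for a large BCM algebra $B$ over $A$.
An element $\eta$ of this kernel has the form $[z(y)/(px_2\cdots x_d)^m]$, where $z\in A[T]$ and $z(y)\in\a B$ for $\a=(p^m,x_2^m,\dots,x_d^m)\subseteq A$.
In particular, $I_A(z(y))\subseteq\a$.

Let $y_1,\dots,y_n\in A^+$ be the roots of $F$, and let $B'$ be a BCM algebra over $A'$.
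The discriminant $g$ is a multiple of $F'(y)$, so it belongs to $\dd(R_0/A)$.
Theorem \ref{main} (2) therefore shows that $g^\epsilon z(y_i)\in\a B'$ for all $i$.
Let $\b_i$ be the ideal of $B'/\a B'$ generated by $(T-y_i)^\epsilon$.
Since $T-y_i$ divides $z-z(y_i)$, we get $g^\epsilon z\in\bigcap_i\b_i$.

The element $(y_i-y_j)^\epsilon$ is integral over $((T-y_i)^\epsilon,(T-y_j)^\epsilon)$, so $(y_i-y_j)^{2\epsilon}\in\b_i+\b_j$ by Theorem \ref{known} (4).
Thus $g^\epsilon\in\prod_{i<j}(\b_i+\b_j)$.
For ideals in any ring one has
$$\prod_{i<j}(\b_i+\b_j)\cdot\bigcap_i\b_i\subseteq\prod_i\b_i.$$
Indeed, this is clear for two ideals, and follows in general by induction from $\prod_{i<n}(\b_i+\b_n)\subseteq\prod_{i<n}\b_i+\b_n$.
Hence $g^{2\epsilon}z\in(\a,F^\epsilon)B'$, and so
$$F^{1-\epsilon}g^{2\epsilon}z\in(\a,F)B'.$$
Every $u\in\tau(\omega_{A'},F^{1-\epsilon}g^{2\epsilon})$ is the image of $F^{1-\epsilon}g^{2\epsilon}$ under an $A'$-linear map $B'\to A'$.
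Applying this map yields $uz\in(\a,F)A'$, that is, $u\eta=0$.
\end{proof}

\begin{thm}\label{multiplier}
Let $R$ be a complete normal local domain of mixed characteristic. Then for every $0\ne f\in R$ and every $t$,
$$\tau(\omega_R,f^t)[1/p]=\tau_+(\omega_R,f^t)[1/p]=\J(\omega_{R[1/p]},f^t).$$
\end{thm}
\begin{proof}
There is an alteration $Y$ with $Y[1/p]$ regular, so \eqref{plusalt} gives the inclusions from left to right.
It remains to show that the third module is contained in the first.
By Remark \ref{taurem} (3) and the description of multiplier modules by regular alterations, we may assume that $t=0$.

We keep the notation of Lemma \ref{adjunction}.
Let $W\to\Spec A'[1/p]$ be a log resolution of $\Div(Fg)$ obtained by blowing up regular centers, such that the strict transform $H$ of $\Div F$ is regular.
Then $H^0(H,\omega_H)=\J(\omega_{R[1/p]})$ and $H^1(W,\omega_W)=0$.
The sequence
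$$0\to\omega_W\to\omega_W(H)\to\omega_H\to0$$
shows that the ideal $H^0(W,\omega_W(H-\Div_WF))$ of $A'[1/p]$ maps onto $\J(\omega_{R[1/p]})\subseteq R_0[1/p]$.
Since $g$ does not vanish along $H$, for small $\epsilon>0$ we have
$$\lfloor(1-\epsilon)\Div_WF+2\epsilon\Div_Wg\rfloor\le\Div_WF-H.$$
So this ideal is contained in $\J(\omega_{A'[1/p]},F^{1-\epsilon}g^{2\epsilon})$.
Lemmas \ref{regular} and \ref{adjunction} now give $\J(\omega_{R[1/p]})\subseteq\tau(\omega_R)[1/p]$.
\end{proof}

\begin{cor}\label{allprimes}
The equality $\tau(\omega_R,f^t)R'=\tau(\omega_{R'},f^t)$ holds for every regular homomorphism $R\to R'$ of complete normal local domains containing $\Z_{(p)}$.
In particular, it holds for $R'=\widehat{R_\p}$, where $\p$ is any prime ideal of $R$.
\end{cor}
\begin{proof}
If $p$ is not a unit in $R'$, this is Corollary \ref{basechange}.
Otherwise the map factors through $R[1/p]$, and we use Theorem \ref{multiplier} and regular base change for multiplier modules.
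\end{proof}

\section{Stabilization of trace images}
In this section, $T$ is an excellent local ring of residue characteristic $p$ with a dualizing complex, and $R$ is a normal domain of characteristic zero and of finite type over $T$.
All canonical modules are derived from a fixed dualizing complex of $T$.
The following lemma is essentially known (cf. \cite[Section 4]{BMP1}).

\begin{lem}\label{completion}
Let $\p$ be a prime of $R$ containing $p$, and put $O=R_\p$. Then
$$\tau_+(\omega_{\widehat O},f^t)=\bigcap_Y\tau_Y(f^t)\widehat O,$$
where $Y$ runs through either all alterations or all finite alterations of $\Spec R$.
\end{lem}
\begin{proof}
The base change of $Y$ to $\widehat O$ is a disjoint union of alterations, so \eqref{plusalt} gives the inclusion $\subseteq$.
For the converse, let $d=\dim O$ and let $\eta\in H^d_\p(O)$ be such that $f^t\eta$ vanishes in $H^d_\p(\widehat O^+)$.
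By local duality it suffices to show that it vanishes in $H^d_\p(O^+)$.

The hypothesis is expressed by finitely many equations in a finite extension of $\widehat O$.
By Popescu's theorem these descend to a finite algebra $S_0$ over a smooth $O$-algebra $O_0$ mapping to $\widehat O$, with $\Spec S_0\to\Spec O_0$ surjective.
By smoothness, $O_0$ maps to the henselization $O^h$.
Passing to a component of $S_0\otimes_{O_0}O^h$ that dominates $O^h$, we see that $f^t\eta$ vanishes over $(O^h)^+$, which is the localization of $O^+$ at a maximal ideal.
The $O$-automorphisms of $O^+$ permute the maximal ideals transitively and multiply $f^t$ by roots of unity.
Hence $f^t\eta$ vanishes at every maximal ideal of $O^+$.
\end{proof}

\begin{thm}\label{single}
Let $0\ne f\in R$, and let $c$ be a nonzero multiple of $pf$ such that $R[1/c]$ is regular.
For every sufficiently small $\epsilon>0$ there is an alteration $Y\to\Spec R$ such that
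$$\tau_{Y'}(f^tc^\epsilon)\widehat{R_\p}=\tau(\omega_{\widehat{R_\p}},f^t)$$
for every prime $\p$ of $R$ and every alteration $Y'$ dominating $Y$.
\end{thm}
\begin{proof}
Write $\tau_\p=\tau(\omega_{\widehat{R_\p}},f^t)$.

\begin{cl}
There are a Noetherian faithfully flat $R$-algebra $\widetilde R$ and a submodule $M\subseteq\omega_R\otimes_R\widetilde R$ such that, for every prime $\mathfrak P$ of $\widetilde R$ with contraction $\p$, the modules $M$ and $\tau_\p$ have the same extension to the completion of $\widetilde R_{\mathfrak P}$.
Moreover, there is $\epsilon_0>0$ such that $\tau(\omega_{\widehat{R_\p}},f^tc^\epsilon)=\tau_\p$ for all $\p$ and all $\epsilon\le\epsilon_0$.
\end{cl}
\begin{proof}[Proof of Claim]
We may assume that $T\subseteq R=T[y_1,\dots,y_n]$.
Consider the graded ring $S=T[u,uy_1,\dots,uy_n]\subseteq R[u]$, with homogeneous maximal ideal $\mathfrak M$.
The completion $\widetilde S$ of the normalization of $S_{\mathfrak M}$ is a finite product of complete normal local domains of mixed characteristic.
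Put $\widetilde R=\widetilde S[1/u]$.
Since $S[1/u]=R[u^{\pm1}]$, the map $R\to\widetilde R$ is regular and $\omega_{\widetilde S}[1/u]=\omega_R\otimes_R\widetilde R$.
The map is faithfully flat, because for every $\p$ the homogeneous prime $\p R[u^{\pm1}]\cap S$ is contained in $\mathfrak M$.

Choose $k$ such that $u^kf$ and $u^kc$ lie in $S$, and set $M=\tau(\omega_{\widetilde S},(u^kf)^t)[1/u]$, taken factor by factor.
By Corollary \ref{allprimes}, both $M$ and $\tau_\p$ extend to the test module of $f^t$ over the completion of $\widetilde R_{\mathfrak P}$.
The same reasoning applies to $f^tc^\epsilon$, and for small $\epsilon$ it produces the same module $M$, by Lemma \ref{Ibasic} (4).
The last assertion follows by faithful flatness.
\end{proof}

Fix $0<\epsilon\le\epsilon_0$ and write $M_Y=\tau_Y(f^tc^\epsilon)$. For every $\p$ we have
\begin{equation}\label{pointwise}
\tau_\p=\bigcap_YM_Y\widehat{R_\p}.
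\end{equation}
Indeed, if $p\in\p$, then $\tau_+(\omega_{\widehat{R_\p}},f^tc^\epsilon)=\tau_\p$ by the claim and Corollary \ref{testelt}, and Lemma \ref{completion} applies.
If $p\notin\p$, then $M_Y\widehat{R_\p}=\tau_\p$ whenever $Y[1/p]$ is regular, and such $Y$ are cofinal.

Let $Z_Y$ be the set of primes $\p$ with $M_Y\widehat{R_\p}\ne\tau_\p$.
By the claim and \eqref{pointwise}, $M\subseteq M_Y\widetilde R$, and the preimage of $Z_Y$ in $\Spec\widetilde R$ is the support of $M_Y\widetilde R/M$.
Since $\widetilde R$ is Noetherian, we can choose $Y$ with $Z_Y$ minimal.
We must show that $Z_Y$ is empty.

Suppose not, and let $\p$ be a minimal element of $Z_Y$.
A nonmaximal prime $\q$ of $\widehat{R_\p}$ lies over a prime $\p'\subsetneq\p$.
By Corollary \ref{allprimes}, $\tau_\p$ and $\tau_{\p'}$ have the same extension to the completed local ring at $\q$. Since $\p'\notin Z_Y$, this is also the extension of $M_Y$.
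Therefore $M_Y\widehat{R_\p}/\tau_\p$ has finite length.
The descending family of its submodules $M_{Y'}\widehat{R_\p}/\tau_\p$, for $Y'$ dominating $Y$, must then stabilize, and its stable value is zero by \eqref{pointwise}.
Thus $Z_{Y'}\subsetneq Z_Y$ for some $Y'$, contrary to the choice of $Y$.
\end{proof}

\begin{cor}\label{sheaf}
Let $X$ be a normal integral scheme of finite type over $T$ whose function field has characteristic zero, and let $\Delta\ge0$ be a $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier.
There is a unique coherent ideal $\tau(X,\Delta)$ which is the multiplier ideal on $X[1/p]$ and whose completed stalk at every point of residue characteristic $p$ is the BCM test ideal.

In particular, the BCM-regular points of residue characteristic $p$ and the klt points of $X[1/p]$ together form an open subset of $X$.
\end{cor}
\begin{proof}
On small affine open sets the ideal exists by Theorem \ref{single} and Remark \ref{taurem} (1).
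A coherent ideal is determined by its completed stalks, so these ideals glue.
\end{proof}

The base $T$ was needed only to construct the ring $\widetilde R$. This suggests the following question.

\begin{ques}
Does Corollary \ref{sheaf} hold for every excellent normal integral scheme that is flat over $\Z_{(p)}$ and has a dualizing complex?
\end{ques}

\section{Appendix: Openness of splinter loci}
Let $V$ be a complete discrete valuation ring of mixed characteristic.
Over $V$, the trace images stabilize even without the factor $c^\epsilon$.
As in \cite[Theorem 2.9]{TT}, the reason is that the descending family is governed by its part in one fixed degree, where it is confined to a module of finite length.
The generation statement in the proof is a variant, for a single alteration, of the global generation theorem of \cite{HLS}.

\begin{thm}\label{unperturbed}
Let $R$ be a normal domain, flat and of finite type over $V$, and let $0\ne f\in R$.
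There is an alteration $Y\to\Spec R$ such that $\tau_{Y'}(f^t)=\tau_Y(f^t)$ for every alteration $Y'$ dominating $Y$.
\end{thm}
\begin{proof}
Replacing $R$ by the normalization of $R[f^t]$, we may assume that $t=0$.
Let $X$ be a normal projective closure of $\Spec R$ over $V$.
Alterations of $\Spec R$ extend to alterations of $X$, so it suffices to show that the trace images $\tau_Y\subseteq\omega_X$ of the alterations $Y\to X$ stabilize.
We consider only those $Y$ that are projective with $Y[1/p]$ regular, as they are cofinal.

Choose a finite surjection $X\to\PP=\PP^n_V$, and let $L$ be the pullback of $\OO(1)$.
Let $\mathcal K_Y$ be the derived pushforward to $\PP$ of the dualizing complex of $Y$, shifted so that it lies in nonnegative degrees and $\mathcal H^0(\mathcal K_Y)$ is the pushforward of $\omega_Y$.

\begin{cl}
Given $Y$ and $i,j>0$, there is $Y'$ dominating $Y$ such that the map $H^i(\PP,\mathcal K_{Y'}(j))\to H^i(\PP,\mathcal K_Y(j))$ is zero.
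\end{cl}
\begin{proof}[Proof of Claim]
The target has finite length, by Kawamata-Viehweg vanishing on $Y[1/p]$.
Its Matlis dual is $H^{n+1-i}{\bf R}\Gamma_{(p)}{\bf R}\Gamma(Y,L^{-j})$.
The pullback of $L$ is big and semiample, so Bhatt's vanishing theorem (\cite{Bh}, \cite[Section 3]{BMP1}) states that the direct limit of these groups over the finite covers of $Y$ is zero.
A module of finite length is already killed by one cover.
\end{proof}

Fix $j>n$ so large that the last assertion of Theorem \ref{finitetype} holds.
Let $H_Y$ be the image of $H^0(Y,\omega_Y\otimes L^j)$ in $H^0(X,\omega_X\otimes L^j)$. Then
$$H^0(X,\tau(\omega_X)\otimes L^j)\subseteq H_Y\subseteq H^0(X,\tau_Y\otimes L^j).$$
The outer terms are finitely generated $V$-modules which agree after inverting $p$, so their quotient has finite length.
We can therefore fix $Y$ with $H_{Y'}=H_Y$ for all $Y'$ dominating $Y$.
Define $\mathcal G\subseteq\omega_X$ by requiring that $H_Y$ generate $\mathcal G\otimes L^j$.
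Then $\mathcal G\subseteq\tau_{Y'}$ for all these $Y'$, and it remains to find one with $\tau_{Y'}\subseteq\mathcal G$.

The Koszul resolution of the diagonal of $\PP$ gives the Beilinson spectral sequence
$$E_1^{-a,b}=\Omega^a_{\PP/V}(a)\otimes_VH^b(\PP,\mathcal K_Y(j-a))\ \Rightarrow\ \mathcal H^{b-a}(\mathcal K_Y)(j)\qquad(0\le a\le n),$$
which is functorial in $Y$.
Let $\mathcal C_Y$ be the cokernel of its edge map
$$\OO_\PP\otimes_VH^0(Y,\omega_Y\otimes L^j)\longrightarrow\mathcal H^0(\mathcal K_Y)(j).$$
It has a functorial filtration whose $n$ graded pieces are subquotients of $E_1^{-a,a}$ for $1\le a\le n$.
By the claim, a further alteration induces the zero map on all graded pieces.
Repeating this $n$ times, we obtain $Y'$ such that $\mathcal C_{Y'}\to\mathcal C_Y$ is zero.
Thus $\mathcal H^0(\mathcal K_{Y'})(j)$ maps into the subsheaf generated by $H^0(Y,\omega_Y\otimes L^j)$.
Taking the trace to $X$, we get $\tau_{Y'}\subseteq\mathcal G$.
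\end{proof}

Recall that a Noetherian domain is a \textit{splinter} if it is a direct summand of each of its finite extensions.

\begin{cor}\label{splinter}
Let $R$ be a $\Q$-Gorenstein normal domain, flat and of finite type over $V$.
Then the set of primes $\p$ such that $R_\p$ is a splinter is open in $\Spec R$.
\end{cor}
\begin{proof}
We may assume that $K_R\ge0$ and $nK_R=\Div f$.
For a finite normal extension domain $S$ containing $f^{1/n}$ one has $\Hom_R(S,R)=f^{1/n}\omega_S$.
So $\tau_{\Spec S}(f^{1/n})$ is the image of the evaluation map $\Hom_R(S,R)\to R$.
Take $Y$ as in Theorem \ref{unperturbed} with $t=1/n$.
If $p\in\p$, then Lemma \ref{completion} shows that $R_\p$ is a splinter if and only if $\tau_Y(f^{1/n})\not\subseteq\p$.
If $p\notin\p$, then $R_\p$ is a normal $\Q$-algebra and hence a splinter.
The complement of the splinter locus is therefore the closed set defined by $\tau_Y(f^{1/n})+pR$.
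\end{proof}

\begin{thebibliography}{BMP2}
\bibitem[ABL]{ABL} J. Alvarez-Montaner, M. Blickle and G. Lyubeznik, Generators of $D$-modules in positive characteristic, Math. Res. Lett. \textbf{12} (2005).

\bibitem[An1]{An1} M. Andr\'e, Localisation de la lissit\'e formelle, Manuscripta Math. \textbf{13} (1974).

\bibitem[An2]{An2} M. Andr\'e, Homomorphismes r\'eguliers en caract\'eristique $p$, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{316} (1993).

\bibitem[AnY]{AnY} Y. Andr\'e, Le lemme d'Abhyankar perfecto\"ide, Publ. Math. IH\'ES \textbf{127} (2018).

\bibitem[Bh]{Bh} B. Bhatt, Cohen-Macaulayness of absolute integral closures, arXiv:2008.08070.

\bibitem[BMP1]{BMP1} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic, Publ. Math. IH\'ES \textbf{138} (2023).

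\bibitem[BMP2]{BMP2} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, Test ideals in mixed characteristic: a unified theory up to perturbation, with an appendix by R. Datta, arXiv:2401.00615.

\bibitem[BS]{BS} B. Bhatt and P. Scholze, Prisms and prismatic cohomology, Ann. of Math. \textbf{196} (2022).

\bibitem[BST]{BST} M. Blickle, K. Schwede and K. Tucker, F-singularities via alterations, Amer. J. Math. \textbf{137} (2015).

\bibitem[CFM]{CFM} H. Cai, A. Fayolle, L. Ma, K. Schwede, I. Smirnov, K. Tucker and J. Waldron, Perfectoid pure and signature pairs, arXiv:2610.22059.

\bibitem[CLM]{CLM} H. Cai, S. Lee, L. Ma, K. Schwede and K. Tucker, Perfectoid signature, perfectoid Hilbert-Kunz multiplicity, and an application to local fundamental groups, arXiv:2209.04046.

\bibitem[CS]{CS} K. \v Cesnavi\v cius and P. Scholze, Purity for flat cohomology, Ann. of Math. \textbf{199} (2024).

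\bibitem[DT]{DT} R. Datta and K. Tucker, Openness of splinter loci in prime characteristic, J. Algebra \textbf{629} (2023).

\bibitem[dFM]{dFM} T. de Fernex and M. Musta\c t\u a, Limits of log canonical thresholds, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Ga]{Ga} O. Gabber, Observations made after the MSRI workshop ``Hot Topics: The Homological Conjectures'', notes, 2018.

\bibitem[EGA]{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, premi\`ere partie, Publ. Math. IH\'ES \textbf{20} (1964).

\bibitem[HLS]{HLS} C. Hacon, A. Lamarche and K. Schwede, Global generation of test ideals in mixed characteristic and applications, arXiv:2106.14329.

\bibitem[HT]{HT} N. Hara and S. Takagi, On a generalization of test ideals, Nagoya Math. J. \textbf{175} (2004).

\bibitem[LS]{LS} G. Lyubeznik and K. E. Smith, On the commutation of the test ideal with localization and completion, Trans. Amer. Math. Soc. \textbf{353} (2001).

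\bibitem[MS1]{MS1} L. Ma and K. Schwede, Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers, Invent. Math. \textbf{214} (2018).

\bibitem[MS2]{MS2} L. Ma and K. Schwede, Singularities in mixed characteristic via perfectoid big Cohen-Macaulay algebras, Duke Math. J. \textbf{170} (2021).

\bibitem[Mu]{Mu} M. Musta\c t\u a, The multiplier ideals of a sum of ideals, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem[RS]{RS} S. Rodr\'iguez-Villalobos and K. Schwede, The Brian\c con-Skoda theorem via weak functoriality of big Cohen-Macaulay algebras, arXiv:2406.02433.

\bibitem[TT]{TT} S. Takagi and R. Takahashi, $D$-modules over rings with finite F-representation type, Math. Res. Lett. \textbf{15} (2008).

\bibitem[Te]{Te} M. Temkin, Functorial desingularization over $\Q$: boundaries and the embedded case, Israel J. Math. \textbf{224} (2018).
\end{thebibliography}

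\end{document}
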